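\documentclass[11pt, reqno]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb,esint,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\h}{\hbar}
\newcommand{\ep}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\AL}{\mathcal A_E}
\newcommand{\FE}{\mathcal F_E}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Op}{P}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Nodal Sets and Decay Rates]{Nodal Sets and Decay Rates of
Schr\"odinger Eigenfunctions in the Forbidden Region}
\author{Claude}
\date{Autonomous unpublished manuscript}

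\begin{document}

\begin{abstract}
We study the nodal sets of arbitrary eigenfunctions of
$-\frac{\h^2}{2}\Delta+V$ in the classically forbidden region $\{V>E\}$.
Along a subsequence, such eigenfunctions decay like $e^{-\phi/\h}$. For smooth
confining potentials in the plane, we prove that $\h$ times the nodal length
converges to the measure with density
$\frac1\pi(|\nabla\phi|^2-2(V-E))_+^{1/2}$. In higher dimensions, for $V$
analytic in the forbidden region, the same density gives upper and lower bounds
with constants that depend only on the dimension. If the caustic is connected,
the nodal volume is therefore $o(\h^{-1})$ exactly when $\phi$ is the Agmon
distance up to an additive constant. We show that almost all eigenfunctions of
a classically ergodic system decay at the Agmon rate and have nodal volume
$o(\h^{-1})$ in the forbidden region.
\end{abstract}
\maketitle

\section{Introduction}
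In this article we determine what governs the size of the nodal set of an
individual eigenfunction of
\begin{equation}\label{E:op}
\Op_\h:=-\frac{\h^2}{2}\Delta_{\R^d}+V(x),\qquad d\ge2,
\end{equation}
in the region that a classical particle cannot enter. Our assumptions on $V$
are listed in \eqref{E:V}. An energy $E$ splits $\R^d$ into the allowed and
forbidden regions
\[\AL:=\{V\le E\},\qquad \FE:=\{V>E\},\]
which meet along the caustic $\partial\AL$. Let $u_\h$ be real eigenfunctions
with eigenvalues tending to $E$, and put $Z_\h=\{u_\h=0\}$. We write $\HH^{k}$
for $k$-dimensional Hausdorff measure.

Inside $\AL$, the equation forces oscillation at wavelength $\h$. For analytic
$V$, Jin \cite{Jin} extended the theorem of Donnelly-Fefferman \cite{DF} and
showed that $\HH^{d-1}(Z_\h\cap B)$ has order $\h^{-1}$ in each ball $B$ there.
Nothing forces oscillation in $\FE$. Jin's upper bound remains true, and
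Canzani-Toth \cite{CT} proved a bound of the same order for intersections with
curves, but the actual size depends on the eigenfunction. For the isotropic
harmonic oscillator, the radial eigenfunction has no zeros in $\FE$, and
eigenfunctions of maximal angular momentum have nodal volume of order $\h^{-1}$.
Random eigenfunctions have expected nodal volume of order $\h^{-1/2}$, by
Hanin-Zelditch-Zhou \cite{HZZ}. Chaotic systems were studied heuristically by
Bies-Heller \cite{BiH}.

Beck-Hanin \cite{BH} emphasized the lack of matching deterministic upper and
lower bounds in $\FE$, and asked what happens for other Schr\"odinger operators.
They treated small radial perturbations of the oscillator, where variables
separate and the nodal set at infinity is decided by the component that decays
most slowly.

We show that the rate of decay decides the size of the nodal set in general,
with no symmetry or randomness. To see what to expect, freeze the
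potential, so that $\h^2\Delta u=qu$ with $q=2(V-E)$ a positive constant. This
equation has the solutions
\begin{equation}\label{E:model}
e^{-ax_1/\h}\cos(kx_2/\h),\qquad k^2=a^2-q.
\end{equation}
Decay faster than $\sqrt q$ is paid for by transverse oscillation, and the nodal
density is $k/\pi\h$. Our main results, Theorems \ref{T:plane} and
\ref{T:higher}, say that this relation holds asymptotically for every sequence of
eigenfunctions: exactly if $d=2$, and up to dimensional constants if $d\ge3$ and
$V$ is analytic in $\FE$. Theorems \ref{T:dich} and \ref{T:erg} then describe when the
nodal volume is $o(\h^{-1})$. Theorem \ref{T:half} gives a deterministic upper bound
that accounts for the exponent $1/2$ of \cite{HZZ}.

Two other lines of work are closely related. For Laplace eigenfunctions on
surfaces, Nazarov-Polterovich-Sodin \cite{NPS} and Roy-Fortin \cite{RF} compare
nodal length, up to constants, with average growth at the wavelength scale. The
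upper bound in Yau's conjecture was recently proved for smooth surfaces
\cite{OA1} and disproved for smooth metrics in dimensions three and four
\cite{OA2}; the lower bound is due to Logunov \cite{Log}. Such comparisons do
not suffice in $\FE$, where even positive solutions grow by a fixed factor over
each distance $\h$. Secondly, there are lower bounds on the size of $u_\h$.
Toth-Wu \cite{TW} obtained one on annuli near the caustic, with the Agmon distance
multiplied by a constant $\tau_0\ge1$, and asked for $\tau_0=1$; see also Wu
\cite{Wu}. Dalla Venezia-Martinez \cite{DM} proved optimal lower bounds for
resonance widths when the resonant state is not too small in the well.
Proposition \ref{P:agmon} is a close relative of their result. It gives the
constant $1$, point by point, for smooth potentials on $\R^d$.

\section{Statement of Results}
We assume that $V\in C^\infty(\R^d,\R)$ and that, for some $m>0$,
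\begin{equation}\label{E:V}
|\partial^\alpha V|\le C_\alpha(1+|x|)^m,\qquad V\ge C^{-1}|x|^m-C,\qquad
\nabla V\neq0\ \text{ on }\{V=E\}\neq\emptyset.
\end{equation}
Throughout, $\h$ tends to $0$ along a sequence, and $u_\h$ is real with
\[\Op_\h u_\h=E_\h u_\h,\qquad \|u_\h\|_{L^2}=1,\qquad E_\h\to E.\]
Put $q=2(V-E)$ and $q_\h=2(V-E_\h)$, so that $\h^2\Delta u_\h=q_\h u_\h$. Let
$d_E$ be the distance to $\AL$ in the Agmon metric $q_+\,dx^2$.

\begin{definition}
The sequence $u_\h$ has \emph{decay rate} $\phi:\R^d\to[0,\infty]$ if for all $x$
\[\phi(x)=\lim_{r\to0}\liminf_{\h\to0}\big(-\h\log\|u_\h\|_{L^2(B(x,r))}\big)
=\lim_{r\to0}\limsup_{\h\to0}\big(-\h\log\|u_\h\|_{L^2(B(x,r))}\big).\]
\end{definition}

Every sequence has a subsequence with a decay rate, by a diagonal argument over
rational balls. The function $\phi$ is lower semicontinuous, and Agmon's
estimate says that $\phi\ge d_E$. We will show that
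\begin{equation}\label{E:reg}
\phi\in W^{1,1}_{loc}(\FE),\qquad
\phi(x)=\lim_{r\to0}\fint_{B(x,r)}\phi\quad\text{for every }x\in\FE.
\end{equation}
The defect of $\phi$ in the eikonal equation is then the locally integrable function
\begin{equation}\label{E:k}
k:=\big(|\nabla\phi|^2-2(V-E)\big)_+^{1/2}.
\end{equation}

\begin{theorem}\label{T:plane}
Let $d=2$ and let $u_\h$ have decay rate $\phi$. Then \eqref{E:reg} holds, and
for every disc $B\Subset\FE$
\[\lim_{\h\to0}\h\,\HH^1(Z_\h\cap B)=\frac1\pi\int_B k\,dx.\]
\end{theorem}

\begin{theorem}\label{T:higher}
Let $d\ge3$, let $V$ be real analytic in the open set $\FE$, and let $u_\h$ have
decay rate $\phi$. Then \eqref{E:reg} holds, and for every ball $B\Subset\FE$
\[c_d\int_Bk\,dx\le\liminf_{\h\to0}\h\,\HH^{d-1}(Z_\h\cap B)
\le\limsup_{\h\to0}\h\,\HH^{d-1}(Z_\h\cap B)\le C_d\int_Bk\,dx.\]
Here $c_d>0$ depends only on $d$, and
$C_d=\Gamma(\frac d2)/\big(\sqrt\pi\,\Gamma(\frac{d-1}2)\big)$.
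\end{theorem}

\begin{remark}
For a radial potential in the plane, take $u_\h=R(r)\cos\ell\vartheta$ with
$\h\ell\to\lambda$. In the unbounded component of $\FE$ one has
$\phi'(r)^2=q+\lambda^2/r^2$, so $k=\lambda/r$. Theorem \ref{T:plane} returns the
density of the $2\ell$ nodal rays.
\end{remark}

\subsection{Nodal Sets and Agmon's Estimate}
For $y\in\R^d$, let $\gamma_y$ solve $\ddot\gamma=\nabla V(\gamma)$ with
$\gamma(0)=y$ and $\dot\gamma(0)=0$. If $y\in\partial\AL$, we call
$\gamma_y([0,T])$ a \emph{minimizing ray} when its Agmon length is
$d_E(\gamma_y(T))$. These rays cover $\FE$ (see \S\ref{S:agmon}).

\begin{proposition}\label{P:agmon}
Let $d\ge2$, let $V$ satisfy \eqref{E:V}, and let $u_\h$ have decay rate $\phi$.
If $y\in\partial\AL$ and $\phi(y)=0$, then $\phi=d_E$ on every minimizing ray
from $y$. In particular, $\phi=d_E$ on $\FE$ if $\phi$ vanishes on the caustic.
\end{proposition}

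In the next two theorems, we assume that $d=2$ or that $V$ is analytic in $\FE$.

\begin{theorem}\label{T:dich}
Suppose that the caustic is connected and that $u_\h$ has decay rate $\phi$. If
$\phi-d_E$ is constant on $\FE$, then $\HH^{d-1}(Z_\h\cap K)=o(\h^{-1})$ for all
compact $K\subset\FE$. Otherwise there are a ball $B\Subset\FE$ and $c,C>0$ such
that, for small $\h$,
\[c\h^{-1}\le\HH^{d-1}(Z_\h\cap B)\le C\h^{-1}.\]
\end{theorem}

\begin{theorem}\label{T:erg}
Suppose that the Hamiltonian flow on $\{\frac12|\xi|^2+V(x)=E\}$ is ergodic. Let
$\mathcal B_\h$ consist of the members of a real orthonormal eigenbasis of
$\Op_\h$ with eigenvalue in $[E-\h,E+\h]$. There are subsets
$\mathcal B'_\h\subset\mathcal B_\h$ with
$\#\mathcal B'_\h/\#\mathcal B_\h\to1$ such that every sequence
$u_\h\in\mathcal B'_\h$ has decay rate $d_E$, and for all compact $K\subset\FE$
\[\max_{u\in\mathcal B_\h'}\HH^{d-1}(\{u=0\}\cap K)=o(\h^{-1}).\]
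\end{theorem}

Our last result concerns the scales between $\h^{-1}$ and $\h^{-1/2}$.

\begin{theorem}\label{T:half}
Let $B\Subset\FE$ be a ball, and let $S$ be a real analytic solution of
$|\nabla S|^2=q$ near $\overline B$. For a real solution $u\not\equiv0$ of
$\Op_\h u=Eu$ near $\overline B$, put
\[v=e^{S/\h}u,\qquad L=1+\frac12\log\fint_Bv^2-\fint_B\log|v|.\]
Then $\HH^{d-1}(\{u=0\}\cap\tfrac12B)\le C\big(\sqrt{L/\h}+L\big)$, with
$C$ depending only on $S$ and $B$.
\end{theorem}

\begin{remark}
If $u$ is a Gaussian random eigenfunction and the variance of $v(x)$ changes by
at most a bounded factor over $B$, then $\Ex L=O(1)$. Theorem \ref{T:half} then gives
the order $\h^{-1/2}$ of \cite{HZZ} as an upper bound. We do not prove
that the $o(\h^{-1})$ in Theorem \ref{T:erg} can be replaced by
$O(\h^{-1/2})$. Nor do we know whether analyticity is needed in Theorem
\ref{T:higher}.
\end{remark}

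\subsection{Sources of the Methods}
In the plane we divide by a positive solution and use the similarity principle,
as Kenig-Silvestre-Wang \cite{KSW} did for Landis' conjecture. We compute length
from a divergence identity in the spirit of Dong \cite{Dong}, and we identify the
limit by compensated compactness in the manner of Tartar \cite{Tar}. In higher
dimensions, the use of holomorphic extension and of weak type estimates comes from
\cite{DF}, and that of plurisubharmonic limits from Zelditch \cite{Zel}. Equation
\eqref{E:eik} is a multidimensional analogue of the algebraic equations for
limiting Cauchy transforms in Bergkvist-Rullg{\aa}rd \cite{BR}. Exponential
profiles such as $\phi$, which are large deviation rate functions, also appear
in \cite{OA1}.

\section{Proof of Theorems \ref{T:dich} and \ref{T:erg}}
We first deduce Theorems \ref{T:dich} and \ref{T:erg} from Theorems
\ref{T:plane}, \ref{T:higher} and Proposition \ref{P:agmon}. The proposition is
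proved in \S\ref{S:agmon}, and the main theorems in
\S\S\ref{S:plane}--\ref{S:higher}. Let $f$ be continuous, $K$ compact and $U$
open. The definition of $\phi$, a finite covering and Caccioppoli's inequality give
\begin{equation}\label{E:LDP}
\begin{aligned}
\limsup\,\h\log\big\|e^{f/\h}(|u_\h|+|\h\nabla u_\h|)\big\|_{L^2(K)}&\le\max_K(f-\phi),\\
\liminf\,\h\log\|e^{f/\h}u_\h\|_{L^2(U)}&\ge\sup_U(f-\phi).
\end{aligned}
\end{equation}

If $\phi-d_E$ is constant on $\FE$, then $k=0$ a.e. For Theorem \ref{T:dich} it
suffices to prove the converse. Suppose $k=0$ a.e. By \eqref{E:reg}, $\phi$ is
locally Lipschitz, and its variation along a curve in $\FE$ is at most the Agmon
length of the curve. Since the caustic is connected, any two points of
$\{E<V\le E+2\ep\}$ are joined within this set by a curve of Agmon length
$O(\sqrt\ep)$. Hence $\phi$ tends uniformly to a constant $c$ as we approach the
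caustic from $\FE$, and $\phi\le c+d_E$.

For the opposite inequality we use Agmon's identity
\[\int\h^2|\nabla(wu_\h)|^2+q_\h w^2u_\h^2=\int\h^2|\nabla w|^2u_\h^2,\qquad
w=\chi e^{f/\h},\quad f=(1-\delta)\min(d_E,\delta^{-1}),\]
where $\chi=0$ on $\{V\le E+\ep\}$ and $\chi=1$ on $\{V\ge E+2\ep\}$. On the
support of $\chi$, the function $q_\h-|\nabla f|^2$ has a positive lower bound
for small $\h$. So $\|wu_\h\|_{L^2}\le C\|e^{f/\h}u_\h\|_{L^2(\Sigma)}$ with
$\Sigma=\{E+\ep\le V\le E+2\ep\}$. Apply \eqref{E:LDP} and let $\delta\to0$. We
get $\phi-d_E\ge\min_\Sigma(\phi-d_E)$ on $\{V>E+2\ep\}$. Letting $\ep\to0$ gives
$\phi\ge c+d_E$ and proves Theorem \ref{T:dich}.

In the setting of Theorem \ref{T:erg}, the quantum ergodicity theorem of
Helffer-Martinez-Robert \cite{HMR} provides subsets $\mathcal B'_\h$ of
proportion tending to $1$ such that, for every sequence $u_\h\in\mathcal B'_\h$,
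the measures $u_\h^2dx$ converge weakly to the projection of normalized Liouville
measure. This projection has support $\AL$. So the decay rate of any subsequence
vanishes on $\AL$, and it equals $d_E$ by Proposition \ref{P:agmon}. Thus the
whole sequence has decay rate $d_E$, and $k=0$. Applying Theorem \ref{T:plane} or
\ref{T:higher} to a sequence that attains the maximum proves Theorem \ref{T:erg}.

\subsection{Proof of Proposition \ref{P:agmon}}\label{S:agmon}
Since $\gamma_y(t)$ is even in $t$, it is a smooth function of $y$ and $s=t^2$,
and $\gamma_y(t)=y+\frac s2\nabla V(y)+O(s^2)$. Let $y_\ep(z)$,
$z\in\R^{d-1}$, be local parametrizations of $\{V=E-\ep\}$ that depend smoothly
on small $\ep\ge0$. Put $\gamma=\gamma_{y_\ep(z)}(t)$ and
\[S_\ep:=\int_0^t|\dot\gamma|^2\,dt'=s^{3/2}a_\ep(s,z),\]
where $a_\ep$ is positive and smooth in $(\ep,s,z)$. We have
$|\dot\gamma|^2=q(\gamma)+2\ep$, and therefore
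$\partial_t(\dot\gamma\cdot\partial_z\gamma)=\partial_z|\dot\gamma|^2$. Thus,
wherever $(s,z)$ are coordinates on $\R^d$,
\begin{equation}\label{E:Sep}
\nabla S_\ep\cdot\nabla=\partial_t,\qquad|\nabla S_\ep|^2=q+2\ep,\qquad
S_\ep''=\tfrac34a_\ep s^{-1/2}\nabla s\otimes\nabla s+O(1).
\end{equation}
For $\ep=0$ they are coordinates on a one-sided collar of the caustic, and
\eqref{E:Sep} shows that $d_E=S_0$ near the caustic. Beyond a small level set
$\{S_0=\eta\}$, the function $d_E-\eta$ is the distance to a smooth compact
hypersurface in a complete Riemannian metric, whose normal geodesics are the
curves $\gamma_y$. We may therefore use the standard facts about cut points.
Minimizing rays cover $\FE$. Moreover, let $\gamma_y([0,T])$ be minimizing, let
$0<t_1<T$ and let $y_0(0)=y$. Then for small $\rho$ the map
$(s,z)\mapsto\gamma_{y_0(z)}(\sqrt s)$ embeds $[0,t_1^2]\times\{|z|\le\rho\}$,
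and $d_E=S_0$ on its image.

By lower semicontinuity it suffices to prove $\phi\le d_E$ at $\gamma_y(t_1)$
for each such $t_1$. Suppose this fails. Then $\phi\ge d_E+\delta$ near
$\gamma_y(t_1)$ for some $\delta>0$. Fix $\rho$ so small that this neighborhood
contains the face $s=t_1^2$. For small $\ep>0$, the map built from $y_\ep$ is again
an embedding, within $O(\ep)$ of the previous one with all derivatives. From
now on $(s,z)$ denote its coordinates. As $d_E$ is locally Lipschitz, there is
$C_0$ independent of $\ep$ such that
\[S_\ep\le d_E+C_0\ep,\qquad S_\ep''\ge-C_0\]
on its image. The point $y$ has coordinates
$s=2\ep|\nabla V(y)|^{-2}+O(\ep^2)$ and $z=O(\ep)$. Define
\[f=S_\ep+\ep w,\qquad w=\cosh\Lambda t-1-A|z|^2,\qquad
\Omega=\{\sigma\ep<s<t_1^2,\ |z|<\rho\},\]
where $\Lambda^2>4C_0(1+\Lambda)$ and $A\rho^2\ge C_0+\cosh\Lambda t_1$. Note
that $w$ is smooth in $(s,z)$.

We have $f\le d_E\le\phi$ on $|z|=\rho$. For small $\ep$ we also have $f\le\phi$
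on $s=t_1^2$. Further, $f(y)\ge c\ep^{3/2}$, while
$f\le C(\sigma\ep)^{3/2}+O(\ep^2)$ on $s=\sigma\ep$. So we can fix $\sigma>0$ such
that, for small $\ep$,
\begin{equation}\label{E:bdry}
y\in\Omega,\qquad (f-\phi)(y)=f(y)>0,\qquad
f-\phi\le\tfrac12f(y)\ \text{ on }\partial\Omega.
\end{equation}

The operator $e^{f/\h}(-\h^2\Delta+q)e^{-f/\h}$ has principal symbol
$p_f=|\xi|^2-\kappa+2i\xi\cdot\nabla f$, where by \eqref{E:Sep}
\[\kappa=|\nabla f|^2-q=2\ep(1+\Lambda\sinh\Lambda t)+\ep^2|\nabla w|^2.\]
On $\overline\Omega$ we have $|\nabla t|=O(\ep^{-1/2})$, and hence
$\nabla f\cdot\nabla\kappa=2\ep\Lambda^2\cosh\Lambda t+O(\ep^{3/2})$. Also
$f''\ge-2C_0$ for small $\ep$. Where $p_f=0$ we have $|\xi|^2=\kappa$, so
\begin{align*}
\{\re p_f,\im p_f\}&=4f''(\xi,\xi)+2\nabla f\cdot\nabla\kappa\\
&\ge4\ep\big(\Lambda^2-4C_0(1+\Lambda)\big)\cosh\Lambda t-O(\ep^{3/2}).
\end{align*}
Fix $\ep$ so small that this is positive. This is H\"ormander's condition, and
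it is stable under small changes of $E$. It yields the Carleman estimate
\cite[\S7.2]{Zw}
\[\h^{1/2}\|e^{f/\h}v\|_{L^2}\le C\|e^{f/\h}(-\h^2\Delta+q_\h)v\|_{L^2},\qquad
v\in C_c^\infty(\Omega),\]
for small $\h$. By \eqref{E:bdry}, the set
$\{x\in\overline\Omega:f-\phi\ge\frac34f(y)\}$ is a compact subset of $\Omega$.
Take $v=\chi u_\h$ with $\chi\in C_c^\infty(\Omega)$ equal to $1$ near this set.
The right side then involves only $u_\h$ and $\h\nabla u_\h$ on the support of
$\nabla\chi$. So \eqref{E:LDP} gives $f(y)\le\frac34f(y)$, a contradiction. \qed

\section{Background to Proof of Theorems \ref{T:plane} and \ref{T:higher}}
We write $|A|$ for Lebesgue measure and $B_R=B(0,R)$. Functions $w_\h$ are
\emph{bounded in measure} if $\lim_{T\to\infty}\limsup_\h|\{|w_\h|>T\}|=0$.

\subsection{Solutions of Elliptic Equations}\label{S:elliptic}
By Agmon's estimate, $u_\h$ and $\nabla u_\h$ tend to zero locally uniformly in
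$\FE$. On the other hand \cite[Theorem 7.7]{Zw}, for every ball $B$
\begin{equation}\label{E:tunnel}
\|u_\h\|_{L^2(B)}\ge e^{-C_B/\h}\quad\text{for small }\h.
\end{equation}
The function $u_\h(x)\cos(t/\h)$ is annihilated by $\Delta_x+q_\h\partial_t^2$,
which is elliptic on compact subsets of $\FE$, uniformly in small $\h$. Suppose $V$
is analytic near a closed ball $B\subset\FE$. Analytic elliptic regularity (see
also \cite{Jin}) then shows that $u_\h$ extends holomorphically to a complex
neighborhood of any smaller ball, with modulus at most $C\sup_B|u_\h|$. The
neighborhood and $C$ do not depend on $\h$.

Logunov \cite{Log} proved that a harmonic function in the unit ball of $\R^n$
that vanishes at the center has nodal volume at least $c(n)>0$. A real solution of
$\Delta W+k^2W=0$ has a zero in every ball of radius $C(d)/k$, and $W(x)e^{kt}$ is
harmonic. Hence there are $R_0,c_d>0$, depending only on $d$, such that every real
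solution in $B_R\subset\R^d$ satisfies
\begin{equation}\label{E:Log}
\HH^{d-1}(\{W=0\}\cap B_R)\ge2c_d\,k|B_R|\qquad\text{if }kR\ge R_0.
\end{equation}
If $W\not\equiv0$, the set $\{W=|\nabla W|=0\}$ is $\HH^{d-1}$-null \cite{HS}.

\subsection{Limits of Subharmonic Functions}\label{S:sh}
We recall \cite[Theorems 3.2.12, 3.2.13]{Hor}. Let $v_j$ be subharmonic on a
domain in $\R^n$ and locally uniformly bounded above. Either $v_j\to-\infty$
locally uniformly, or a subsequence converges in $L^1_{loc}$ to a subharmonic
function. If subharmonic functions $v_j$ converge in $L^1_{loc}$ to a subharmonic
$v$, then they converge in $W^{1,r}_{loc}$ for $1\le r<n/(n-1)$, and Hartogs' lemma
holds: $\limsup_j\sup_K(v_j-f)\le\sup_K(v-f)$ for $K$ compact and $f$ continuous.
Limits of plurisubharmonic functions are plurisubharmonic.

\subsection{Subharmonic Functions on the Real Axis}
Let $D_r=\{|z|<r\}\subset\CC$, $I=(-1,1)$ and
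$\mathcal U^\mu(z)=\int\log|z-a|\,d\mu(a)$. Let $v\le0$ be subharmonic on $D_4$
and not identically $-\infty$. Write $\mu=\Delta v/2\pi$ for its Riesz measure
and $N(v)=\inf_{D_2}|v|$. The Riesz representation and Harnack's inequality give
\begin{equation}\label{E:Riesz}
v=\mathcal U^{\mu|_{D_3}}+v_0,\qquad v_0\text{ harmonic in }D_3,\qquad
\mu(D_3)+\|v_0\|_{C^2(D_2)}\le CN(v).
\end{equation}

\begin{Lem}\label{L:trace}
Let $\Psi\le0$ be plurisubharmonic on $D_4^d$, $d\ge1$, and let
$N=\inf_{D_2^d}|\Psi|$. Then for $y,y'\in I^d$
\[\int_{I^d}|\Psi(x+iy)|\,dx\le CN,\qquad
\int_{I^d}|\Psi(x+iy)-\Psi(x+iy')|\,dx\le CN|y-y'|.\]
\end{Lem}
\begin{proof}
For $d=1$, use \eqref{E:Riesz} and
$\int_\R\big|\partial_s\log|t+is-a|\big|\,dt\le\pi$. For general $d$, the first
bound follows by applying the case $d=1$ in each variable in turn. For the
second, change one coordinate of $y$ at a time. Apply the case $d=1$ on each
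line, and integrate over the lines using the first bound.
\end{proof}

For a finite positive measure $\mu$ of compact support, let $\sigma$ be its
balayage on $\R$. That is, $\sigma=\int P_a\,d\mu(a)$, where $P_a$ is the Poisson
measure of $a$ in its half-plane, and $P_a=\delta_a$ for real $a$. If
$\mathsf H$ is the Hilbert transform, then $(\mathcal U^\mu)'=\pi\mathsf H\sigma$
as distributions on $\R$. At a.e.\ $t\in\R$, the Cauchy transform
$\int(t-a)^{-1}d\mu(a)$ has real part $\pi\mathsf H\sigma(t)$, and its imaginary part is
bounded by $\pi\,d\sigma/dt$. By Kolmogorov's theorem \cite{Gar}, its modulus
exceeds $\tau$ on a set of measure at most $C\|\mu\|/\tau$.

\begin{Lem}\label{L:weak}
For such $\mu$ and all $r,\tau>0$,
\[\big|\big\{t\in\R:\sup_{|w|\le r}\mathcal U^\mu(t+w)-\mathcal U^\mu(t)>\tau r\big\}\big|
\le C\|\mu\|/\tau.\]
For $r\le1$, the same holds for $v$ on $I$ with $N(v)$ in place of $\|\mu\|$. If
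$\mu$ has finite support, or if $\mathcal U^\mu\in W^{1,1}_{loc}(I)$, then
$|\{t\in I:|(\mathcal U^\mu)'(t)|>\tau\}|\le C\|\mu\|/\tau$.
\end{Lem}
\begin{proof}
Let $a^*=a+2ir$ if $\im a\ge0$, and $a^*=a-2ir$ otherwise. For complex
$|w|\le r$ we have $|t+w-a|\le|t+w-a^*|$. Since
$\log|1+\zeta|\le\re\zeta+\frac12|\zeta|^2$,
\[\log\frac{|t+w-a|}{|t-a|}\le\re\frac{w}{t-a^*}+\frac{r^2}{2|t-a^*|^2}
+\log\frac{|t-a^*|}{|t-a|}.\]
The last two terms are nonnegative, and their integrals over $t\in\R$ are at most
$Cr$. Integrate against $\mu$, and use Kolmogorov's bound for the first term and
Chebyshev's inequality for the others. The second claim follows from
\eqref{E:Riesz}. For the third, take $w=\pm r$ and let $r\to0$; the difference
quotients converge in measure.
\end{proof}

\begin{Lem}\label{L:FM}
Suppose that $v(\bar z)=v(z)$ and that the distributional derivative of $v|_I$
is a measure. Then $v|_I\in W^{1,1}_{loc}$, the restriction of $\mu$ to $I$ is an
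absolutely continuous measure $m(t)\,dt$, and
\[s^{-1}\big(v(t+is)-v(t)\big)\to\pi m(t)\quad\text{in }L^1_{loc}(I)\text{ as }s\downarrow0.\]
\end{Lem}
\begin{proof}
Let $\sigma$ be the balayage of $\mu|_{D_3}$. By \eqref{E:Riesz}, the distribution
$\mathsf H\sigma$ is a measure on $I$. The Fourier transform of
$\sigma+i\mathsf H\sigma$ is bounded and vanishes on the negative half-line. So for real
$\chi\in C_c^\infty(I)$, the measure $\chi(\sigma+i\mathsf H\sigma)$ on
$\R/2\pi\mathbb Z$ has rapidly decreasing negative Fourier coefficients. These can be
removed by subtracting a smooth function, so the F.~and M.~Riesz theorem
\cite{Gar} shows that the measure is absolutely continuous. Taking real and
imaginary parts, and using $\mu|_I\le\sigma$, gives the first two claims.

By symmetry, the difference quotient equals $O(s)+\int_{D_3}K_s(t-a)\,d\mu(a)$, where
$K_s(\zeta)=\frac1{2s}\log|1+s^2\zeta^{-2}|$. On the real line, $K_s$ is an
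approximate identity of mass $\pi$. For nonreal $a$, the norm
$\|K_s(\cdot-a)\|_{L^1(I)}$ is at most $\pi$ and tends to $0$. Dominated
convergence finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{T:plane}}\label{S:plane}
It suffices to prove \eqref{E:reg} and the weak convergence
$\h\,\HH^1|_{Z_\h}\to\pi^{-1}k\,dx$ near each $x_0\in\FE$. Since the limit is
determined by $\phi$, we may pass to subsequences freely. The proof has three
steps. We write $(a_1,a_2)^\perp=(-a_2,a_1)$ and
$n(\theta)=(\cos\theta,\sin\theta)$.

\subsection{Step 1}
We first attach an amplitude and a phase to $u_\h$. Take a small strongly
convex geodesic disc about $x_0$ for the metric $q\,dx^2$, and a Euclidean disc
$D'\ni x_0$ with closure inside it. The distance functions from the boundary points of the
geodesic disc form an uncountable family of smooth solutions of
$|\nabla S|^2=q$ on $\overline{D'}$. Their gradients have disjoint graphs. Along a
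subsequence, the images of Lebesgue measure under
$x\mapsto(x,\h\nabla u_\h/u_\h)$ converge weakly on
$\overline{D'}\times(\R^2\cup\{\infty\})$. One of the graphs is null for the
limit. Fix the corresponding $S$ and put $b=\nabla S$. Then
\begin{equation}\label{E:generic}
|\h\nabla u_\h/u_\h-b|^{-1}\ \text{ is bounded in measure on }D'.
\end{equation}

Let $u_\h^+>0$ solve $\h^2\Delta u_\h^+=q_\h u_\h^+$ in $D'$ with boundary values
$e^{S/\h}$. Choose $M$ with $0\le S\le M$. For fixed $\ep\in(0,1)$ and small
$\h$, the maximum principle gives
\[(1+\ep)S-\ep M\le\h\log u^+_\h\le(1-\ep)S+\ep M.\]
So $\h\log u_\h^+\to S$ uniformly. The fields $b_\h=\h\nabla\log u_\h^+$ are locally
bounded, by Harnack's inequality and gradient estimates on discs of radius $\h$.
They converge weakly to $b$, and $|b_\h|^2=q_\h-\h\dv b_\h$ converges weakly to
$|b|^2$. Hence $b_\h\to b$ in $L^2_{loc}$. We now work on a disc $D\Subset D'$
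containing $x_0$, and define
\[X_\h:=\h\nabla u_\h-u_\h b_\h=\h u_\h^+\nabla(u_\h/u_\h^+),\qquad
w_\h:=u_\h/|X_\h|.\]
By \eqref{E:generic}, $w_\h$ is bounded in measure. In particular $X_\h\not\equiv0$ for
small $\h$. Direct computation gives
\begin{equation}\label{E:divcurl}
\h\dv X_\h=-b_\h\cdot X_\h,\qquad \h\curl X_\h=b_\h^\perp\cdot X_\h.
\end{equation}
Identify vectors with complex numbers and put $F_\h=\overline{X_\h}$. Then
\eqref{E:divcurl} reads $2\h\bar\partial F_\h=-\overline{b_\h}\,\overline{F_\h}$.
So $\h\bar\partial F_\h=\alpha_\h F_\h$ with $\alpha_\h$ uniformly bounded. Let
$\omega_\h$ be the solution of $\bar\partial\omega_\h=\alpha_\h1_D$ given by the Cauchy
transform. It is bounded in $W^{1,r}(D)$ for every $r<\infty$, and
\[F_\h=f_\h e^{\omega_\h/\h}\qquad\text{with }f_\h\text{ holomorphic}.\]
Away from the discrete zero set of $f_\h$, write
$X_\h=e^{\psi_\h/\h}n(\theta_\h)$ with $\theta_\h\in\R/2\pi\mathbb Z$. Thus
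$\psi_\h=\h\log|f_\h|+\re\omega_\h$.

Let $B\Subset D$ be a disc of radius $r$. For some $T$ and all small $\h$, it
contains a point where $|w_\h|\le T$. Integrating $\nabla(u_\h/u_\h^+)$ from that
point gives
\begin{equation}\label{E:uX}
\sup_B|u_\h|\le e^{Cr/\h}(T+2r/\h)\sup_B|X_\h|.
\end{equation}
The subharmonic functions $\h\log|f_\h|$ are bounded above. By \eqref{E:uX} and
\eqref{E:tunnel}, they do not tend to $-\infty$ locally uniformly. By \S\ref{S:sh} we may assume
that they converge in $W^{1,3/2}_{loc}$. We may also assume that $\omega_\h$ converges uniformly,
and weakly in each $W^{1,r}$. So $\psi_\h$ converges weakly in $W^{1,3/2}_{loc}$ to a function $\psi$
that is the sum of a subharmonic and a continuous function. In particular $\psi$ is
upper semicontinuous and is everywhere the limit of its disc averages.

Hartogs' lemma and \eqref{E:uX} give $-\phi\le\psi$. Conversely, Caccioppoli's
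inequality gives $\|X_\h\|_{L^2(B(x,r))}\le C\|u_\h\|_{L^2(B(x,2r))}$ for small $\h$,
and Jensen's inequality gives
$\liminf\h\log\|X_\h\|_{L^2(B(x,r))}\ge\fint_{B(x,r)}\psi$. Hence $\phi=-\psi$ on
$D$, which proves \eqref{E:reg}.

\subsection{Step 2}
Next we determine the statistics of the oscillations of
\[A_\h:=\nabla\psi_\h,\qquad Y_\h:=\h\nabla^\perp\theta_\h.\]
With $n=n(\theta_\h)$, the equations \eqref{E:divcurl} say that
$(A_\h-Y_\h)\cdot n=-b_\h\cdot n$ and $(A_\h-Y_\h)\cdot n^\perp=b_\h\cdot n^\perp$.
That is,
\begin{equation}\label{E:AY}
A_\h=Y_\h+b_\h-2(b_\h\cdot n)n.
\end{equation}
Put $G_\h=\h\nabla\log|f_\h|$, which converges in $L^{3/2}_{loc}$ to some $G$. The
Cauchy-Riemann equations give
\begin{equation}\label{E:split}
A_\h=G_\h+\nabla\re\omega_\h,\qquad Y_\h=G_\h-\nabla^\perp\im\omega_\h.
\end{equation}

The sequence $(\theta_\h,w_\h,A_\h,Y_\h)$ is bounded in measure, so a subsequence
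generates a Young measure \cite{Ball}. This means that for a.e.\ $x$ there is a
random vector $(\theta,w,A,Y)$ with the following property. Whenever a continuous
function of $(\theta_\h,w_\h,A_\h,Y_\h,G_\h,b_\h)$ is locally equi-integrable, its weak
limit at $x$ is the expectation of the same function of
$(\theta,w,A,Y,G(x),b(x))$. By \eqref{E:split}, $A$ and $Y$ have moments of all orders. By
\eqref{E:AY},
\[A=Y+m(\theta),\qquad m(\theta):=b-2\big(b\cdot n(\theta)\big)n(\theta).\]
The point $m(\theta)$ runs at constant speed around the circle of radius
$\beta:=\sqrt{q(x)}$ about the origin. Put $p=\Ex A=-\nabla\phi(x)$ and
$\eta=\Ex Y$. Write $\av g$ for the mean of $g$ over $\R/2\pi\mathbb Z$.

\begin{Lem}\label{L:ident}
For a.e.\ $x$, all continuous $g(\theta)$ and all compactly supported $C^1$
functions $T(\theta,w)$,
\begin{gather}
\Ex[g(\theta)Y]=\av g\,\eta,\label{E:I1}\\
\Ex[g(\theta)\,Y\cdot A]=\av g\,\eta\cdot p,\label{E:I2}\\
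\Ex\big[-T_\theta\,Y^\perp+T_w\,\big(n(\theta)+w(b-A)\big)\big]=0.\label{E:I3}
\end{gather}
\end{Lem}
\begin{proof}
By density, it suffices to treat a fixed $g$ and $T$. If $\av g=0$, then
$g=\mathcal G'$ with $\mathcal G$ periodic. The function $\h\mathcal G(\theta_\h)$
tends to $0$ uniformly. It is bounded and $C^1$ off a discrete set, with gradient in
$L^{3/2}_{loc}$, so it lies in $W^{1,3/2}_{loc}$. Hence
\[g(\theta_\h)Y_\h=\nabla^\perp\big(\h\mathcal G(\theta_\h)\big),\qquad
g(\theta_\h)Y_\h\cdot\nabla\re\omega_\h=-\dv\big(\h\mathcal G(\theta_\h)\nabla^\perp\re\omega_\h\big)\]
both tend to $0$ as distributions. For $g=1$, we have
\[Y_\h\cdot\nabla\re\omega_\h=G_\h\cdot\nabla\re\omega_\h
+\dv\big(\im\omega_\h\,\nabla^\perp\re\omega_\h\big).\]
This converges to the product of the weak limits, because $G_\h$ and $\omega_\h$
converge strongly. All these sequences are bounded in $L^{5/4}_{loc}$. We obtain
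\eqref{E:I1}, and \eqref{E:I2} with $A-G$ and $p-G$ in place of $A$ and $p$.
Adding the scalar product of \eqref{E:I1} with $G$ gives \eqref{E:I2}. Finally,
$\h\nabla\theta_\h=-Y_\h^\perp$ and
$\h\nabla w_\h=n(\theta_\h)+w_\h(b_\h-A_\h)$. So \eqref{E:I3} expresses the fact that
$\nabla(\h T(\theta_\h,w_\h))$ tends weakly to $0$.
\end{proof}

Unless $Y=0$, these identities force the statistics of the model \eqref{E:model}.

\begin{proposition}\label{P:rigid}
For a.e.\ $x$, the event $\{w=0,\,Y\ne0\}$ has probability zero, and
\[\Ex\big[\sgn(w)\,n(\theta)\cdot Y\big]=\frac2\pi\,k(x).\]
\end{proposition}
\begin{proof}
Since $|Y|^2=Y\cdot A-Y\cdot m(\theta)$, equations \eqref{E:I1} and \eqref{E:I2} give
\begin{equation}\label{E:Y2}
\Ex[g(\theta)|Y|^2]=\av{g\,(p-m)}\cdot\eta.
\end{equation}
If $\eta=0$, then $Y=0$ almost surely. In that case $|p|=|\Ex\, m(\theta)|\le\beta$, so
$k(x)=0$ and we are done.

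Otherwise, write $\eta=\kappa e$ with $\kappa>0$ and $|e|=1$. Put
\[a=p\cdot e,\qquad\lambda(\theta)=a-m(\theta)\cdot e.\]
The right side of \eqref{E:Y2} is $\kappa\av{g\lambda}$. Hence $\lambda\ge0$, that
is, $a\ge\beta$. Also $\Ex\lambda(\theta)=a-\Ex(A-Y)\cdot e=\kappa$. By
\eqref{E:Y2} and \eqref{E:I1},
\[\Ex\big[g(\theta)\,|Y-\lambda(\theta)e|^2\big]
=\Ex\big[g(\theta)\lambda(\theta)^2\big]-\kappa\av{g\lambda}.\]
Take $g=(\lambda+\ep)^{-1}$ and let $\ep\downarrow0$. The right side tends to
$\kappa-\kappa=0$. Therefore
\begin{equation}\label{E:Yl}
Y=\lambda(\theta)e\quad\text{and}\quad A\cdot e=a\qquad\text{almost surely}.
\end{equation}

Now \eqref{E:I1} becomes $\Ex[g(\theta)\lambda(\theta)]=\kappa\av g$. The same
choice of $g$ shows that $\av{1/\lambda}<\infty$. So $a>\beta$, and $\theta$ has
density $\kappa/\lambda$ with respect to the uniform distribution. Consequently
\[1=\kappa\av{1/\lambda}=\frac{\kappa}{\sqrt{a^2-\beta^2}},\qquad
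p\cdot e^\perp=\Ex[m(\theta)\cdot e^\perp]=\kappa\av{m\cdot e^\perp/\lambda}=0,\]
the last equality by symmetry. Hence $|p|=a$ and $\kappa=k(x)$.

It remains to find the sign of $w$. Put
$\zeta=(a-b\cdot e)w-n(\theta)\cdot e$, and note that $a-b\cdot e>0$. Take the
scalar product of \eqref{E:I3} with $e$. By \eqref{E:Yl}, this gives
$\Ex[T_w\,\zeta]=0$. With $T=(R^2-\zeta^2)_+^2$ we get
$\Ex[\zeta^2(R^2-\zeta^2)_+]=0$ for every $R$, so $\zeta=0$ almost surely. Thus
$w$ has the sign of $n(\theta)\cdot e$, which is almost surely nonzero. Finally,
\[\Ex\big[\sgn(w)\,n(\theta)\cdot Y\big]=\Ex\big[|n(\theta)\cdot e|\lambda(\theta)\big]
=\kappa\av{|\cos|}=\frac2\pi\,k(x).\qedhere\]
\end{proof}

\subsection{Step 3}
The last step is to compute the length. At a point of $Z_\h$ where $X_\h\ne0$, we
have $n(\theta_\h)=\nabla u_\h/|\nabla u_\h|$. Also
$\h\dv n(\theta_\h)=-n(\theta_\h)\cdot Y_\h$. Hence, away from the zeros of $X_\h$,
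\[2\h\,\HH^1|_{Z_\h}=\sgn(w_\h)\,n(\theta_\h)\cdot Y_\h
+\h\dv\big(\sgn(u_\h)\,n(\theta_\h)\big).\]
The identity holds on all of $D$, since these zeros are isolated, the field under
the divergence is bounded, and $Y_\h\in L^1_{loc}$. The last term tends to $0$ as
a distribution. The first term on the right is bounded in $L^{3/2}_{loc}$. It is
a function of $(\theta_\h,w_\h,Y_\h)$ whose discontinuities lie in
$\{w=0,\,Y\ne0\}$, a null set for the Young measure. So its weak limit is the
corresponding expectation, which is $2k/\pi$ by Proposition \ref{P:rigid}. \qed

\section{Proof of Theorem \ref{T:higher}}\label{S:higher}
Again we may work locally and pass to subsequences. The statement is invariant
under dilations, which multiply $q$ and $k^2$ by the same constant. By
\S\ref{S:elliptic}, after a translation and a dilation we may assume that $q$ and
$u_\h$ are holomorphic on $\{z\in\CC^d:|z|<10d\}$, that $|u_\h|\le1$ there, and that
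$q>0$ at real points. By a partition of unity, it suffices to prove \eqref{E:reg}
in $B_1$ together with
\begin{equation}\label{E:goal}
c_d\int\chi k\le\liminf\,\h\int_{Z_\h}\chi\,d\HH^{d-1}
\le\limsup\,\h\int_{Z_\h}\chi\,d\HH^{d-1}\le C_d\int\chi k
\end{equation}
for $0\le\chi\in C_c^\infty(B_1)$. Let $Q=I^d\supset B_1$. What we prove about
$Q$ holds in every orthonormal frame.

\subsection{Step 1}
We begin by constructing a solution of the complex eikonal equation. By
\eqref{E:tunnel} and \S\ref{S:sh}, we may assume that
$\Psi_\h:=\h\log|u_\h|$ converges in $W^{1,1}_{loc}$ to a plurisubharmonic
$\Psi\le0$, with $\Psi(\bar z)=\Psi(z)$. Let $\psi_\h$ and $\psi$ be the
restrictions to $\R^d$. Lemma \ref{L:trace} applies to $\Psi_\h$ and $\Psi$ with
$N$ bounded. The maps $y\mapsto\Psi_\h(\cdot+iy)\in L^1(Q)$ are thus uniformly
Lipschitz, and so
\begin{equation}\label{E:slices}
\Psi_\h(\cdot+iy)\to\Psi(\cdot+iy)\quad\text{in }L^1(Q),\text{ uniformly in }y\in Q.
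\end{equation}
Lemma \ref{L:trace} also bounds the integral of $N(v)$ when $v$ runs over the
restrictions of $\Psi_\h$ or $\Psi$ to parallel coordinate lines through $Q$ or $Q+iQ$.
We use this below without further comment.

Let $M_r$ be the supremum of $\Psi$ on the polydisc of radius $4r$ about $x\in B_1$.
Lemma \ref{L:trace}, rescaled, gives
$\fint_{B(x,r)}(M_r-\psi)\le C(M_r-\psi(x))$. Since $M_r\downarrow\psi(x)$, the
averages of $\psi$ over $B(x,r)$ tend to $\psi(x)$. Jensen's inequality and
\eqref{E:slices} now give $-\phi\ge\psi$, and Hartogs' lemma gives $-\phi\le\psi$.
So $\phi=-\psi$ on $B_1$.

\begin{proposition}\label{P:eik}
We have $\psi\in W^{1,1}_{loc}(Q)$. Moreover, for a.e.\ $z=x+iy\in Q+iQ$,
\begin{equation}\label{E:eik}
\sum_{j=1}^d\big(\partial_{x_j}\Psi-i\partial_{y_j}\Psi\big)^2=q(z).
\end{equation}
\end{proposition}
\begin{proof}
The functions $\zeta_j=2\partial_{z_j}\Psi_\h=\h\partial_{z_j}u_\h/u_\h$ satisfy
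$\sum_j(\zeta_j^2+\h\partial_{z_j}\zeta_j)=q_\h$ where $u_\h\ne0$. Let $v$ be the
restriction of $\Psi_\h$ to a complex line in the direction $z_j$. Its Riesz
measure is $\h\sum\delta_a$, summed over the zeros of $u_\h$. By \eqref{E:Riesz},
\[|\h\partial_{z_j}\zeta_j|\le\sum_{a\in D_3}\frac{\h^2}{|z_j-a|^2}+C\h N(v)\quad\text{on }D_2,\]
and the sum has at most $CN(v)/\h$ terms. Hence the integral of
$\min(1,|\h\partial_{z_j}\zeta_j|)$ over $D_2$ is at most $CN(v)\h\log(1/\h)$.
Integrating over the lines, we see that $\h\partial_{z_j}\zeta_j\to0$ in measure.
This proves \eqref{E:eik}.

The real part of \eqref{E:eik} gives $|\nabla_x\Psi|\le|\nabla_y\Psi|+C$. Lemma
\ref{L:trace} gives $\fint_{|y|<\ep}\int_Q|\nabla_y\Psi|\le C$. So the functions
$\fint_{|y|<\ep}\Psi(\cdot+iy)\,dy$ are bounded in $W^{1,1}(Q)$. They tend to
$\psi$ in $L^1$ as $\ep\to0$, and hence $\psi$ has bounded variation. By Lemma
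\ref{L:FM}, the derivative of $\psi$ along almost every coordinate line is an
absolutely continuous measure. Therefore $\psi\in W^{1,1}_{loc}$.
\end{proof}

This proves \eqref{E:reg}. Put $p=\nabla\psi$.

\subsection{Step 2}
We now bound the limiting density of zeros on lines. Let $\theta\in S^{d-1}$. Lemma
\ref{L:FM} applies to $\tau\mapsto\Psi(x'+\tau\theta)$ for a.e.\
$x'\in\theta^\perp\cap B_1$. Let $m_\theta(x'+t\theta)$ be the density that it
provides.

\begin{proposition}\label{P:dens}
We have $|p|^2\ge q$ a.e.\ in $B_1$. With $\nu=p/|p|$, for every $\theta\in S^{d-1}$,
\[\pi m_\theta\le k\,|\theta-(\theta\cdot\nu)\nu|\qquad\text{a.e.\ in }B_1.\]
\end{proposition}
\begin{proof}
By Lemmas \ref{L:trace} and \ref{L:FM} and dominated convergence over lines, the limit
\[J(\cdot,Y)=\lim_{s\downarrow0}s^{-1}\big(\Psi(\cdot+isY)-\psi\big)\]
exists in $L^1_{loc}(B_1)$ for every $Y\in\R^d$, and $J(\cdot,\theta)=\pi m_\theta$.
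As an $L^1$-valued function of $Y$, it is Lipschitz and positively homogeneous of
degree one. Consider the blow-ups
\[\Psi^{x,s}(X+iY)=s^{-1}\big(\Psi(x+sX+isY)-\psi(x)\big).\]
For fixed $X+iY$, they converge in $L^1_{loc}(dx)$ to $p(x)\cdot X+J(x,Y)$, with norms at most
$C(|X|+|Y|)$. Indeed, $\psi\in W^{1,1}_{loc}$ and translation is continuous in
$L^1$. By Fubini's theorem there is a sequence $s\to0$ along which, for a.e.\
$x$, the convergence holds in $L^1_{loc}(\CC^d)$.

The blow-ups are plurisubharmonic, so their gradients converge too, and
\eqref{E:eik} passes to the limit. Its real and imaginary parts give
\[|\nabla_YJ|^2=|p(x)|^2-q(x),\qquad p(x)\cdot\nabla_YJ=0\qquad\text{for a.e.\ }Y.\]
So $|p|^2\ge q$. Moreover, $J(x,\cdot)$ agrees a.e.\ with a homogeneous
$k(x)$-Lipschitz function that is constant in the direction $\nu(x)$. Hence
$J(x,Y)\le k|Y-(Y\cdot\nu)\nu|$ for a.e.\ $(x,Y)$. By continuity in $L^1$, this
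holds a.e.\ in $x$ for every $Y$.
\end{proof}

The upper bound in \eqref{E:goal} follows. Let $0\le\rho\in C_c^\infty(I)$ with
$\rho(0)=1$, let $0<\ep<1$, and let $\mathbf n$ be the unit normal to $Z_\h$. By the area formula,
the left side below is $\h$ times a weighted count of the real zeros on lines parallel to
$\theta$. The right side is the integral of $\chi(x)\rho(s/\ep)$ against the
Riesz measures on the complexified lines, so it also counts the nonreal zeros:
\[\h\int_{Z_\h}\chi|\mathbf n\cdot\theta|\,d\HH^{d-1}\le\frac1{2\pi}\iint
\Psi_\h(x+is\theta)\,\big((\theta\cdot\nabla_x)^2+\partial_s^2\big)\big[\chi(x)\rho(s/\ep)\big]\,dx\,ds.\]
For fixed $\ep$, the right side is bounded uniformly in $\theta$ and $\h$. By
\eqref{E:slices}, it tends to the same expression with $\Psi$ in place of $\Psi_\h$.
As $\ep\to0$, that expression tends to $\int\chi m_\theta$. Now integrate over
$\theta$, using Fatou's lemma, Proposition \ref{P:dens} and
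\[\int_{S^{d-1}}|(\theta_2,\dots,\theta_d)|\,d\theta
=\pi C_d\int_{S^{d-1}}|\theta_1|\,d\theta.\]

\subsection{Step 3}
For the lower bound we examine $u_\h$ at scale $\h$. For $x\notin Z_\h$, put
\[U_{\h,x}(X)=u_\h(x+\h X)/u_\h(x).\]

\begin{proposition}\label{P:micro}
For each $R$, the function $x\mapsto\sup_{B_R}|U_{\h,x}|$ is bounded in measure on
$B_1$. So is $\nabla\psi_\h=\h\nabla u_\h/u_\h$. Moreover,
$p\cdot\nabla\psi_\h\to|p|^2$ in measure on $B_1$.
\end{proposition}
\begin{proof}
Let $\Psi_\h^{j}(z)$ be the supremum of $\Psi_\h(z+w)$ over all $w\in\CC^j\times\{0\}$ with
$|w_1|,\dots,|w_j|\le R\h$. These functions are plurisubharmonic, and
$\Psi_\h=\Psi_\h^0\le\Psi_\h^j\le0$. Lemma \ref{L:weak}, applied on lines in the direction $x_j$,
gives
\[|\{x\in Q:\Psi^j_\h(x)-\Psi_\h^{j-1}(x)>\tau R\h\}|\le C/\tau.\]
Summing over $j$, we get $\sup_{B_R}|U_{\h,x}|\le e^{dR\tau}$ outside a set of
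measure $C/\tau$. The second claim follows from elliptic estimates, since
$\nabla\psi_\h(x)=\nabla U_{\h,x}(0)$.

For the third, we show that for every closed cube $K\subset B_1$, unit vector
$\theta$ and $\delta>0$,
\begin{equation}\label{E:dir}
\limsup_{\h\to0}\big|\{x\in K:|\theta\cdot(\nabla\psi_\h-p)|>\delta\}\big|
\le\frac C\delta\int_Km_\theta\le\frac C\delta\int_Kk\,|\theta-\nu|,
\end{equation}
with $C$ absolute. The second inequality follows from Proposition \ref{P:dens}. For the first, pass
to a subsequence that attains the $\limsup$. Let $v_\h,v$ be the restrictions of
$\Psi_\h,\Psi$ to a line $x'+\CC\theta$, with Riesz measures $\mu_\h,\mu$. By
\eqref{E:slices}, we may assume that $v_\h\to v$ in $L^1(I+iI)$ for a.e.\ $x'$.

Let $\ell\subset I$ be the segment in which the line meets $K$. Let
$\rho\in C_c^\infty(I+iI)$ satisfy $0\le\rho\le1$ and equal $1$ near $\ell$. The
functions $v_\h-\mathcal U^{\rho\mu_\h}$ are harmonic on a fixed neighborhood of
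$\ell$. They converge to $v-\mathcal U^{\rho\mu}$ as distributions, and hence in
$C^1(\ell)$. Also $\mathcal U^{\rho\mu}$ differs from $v$ by a smooth function near
$\ell$, so it is of class $W^{1,1}$ there. The last part of Lemma \ref{L:weak},
applied on an interval around $\ell$, gives
\[\limsup_{\h\to0}|\{t\in\ell:|v_\h'-v'|>\delta\}|\le\frac C\delta\int\rho\,d\mu.\]
Shrinking the support of $\rho$ replaces the integral by
$\mu(\ell)=\int_\ell m_\theta$. Integration over $x'$ proves \eqref{E:dir}.

By addition over subcubes, \eqref{E:dir} also holds for unit vector fields
$\theta(x)$ that are constant on the cubes of a subdivision of $K$. Choose such
fields converging to $\nu$ a.e. Then the right side of \eqref{E:dir} tends to $0$.
Since $\nabla\psi_\h-p$ is bounded in measure, we conclude that
$\nu\cdot(\nabla\psi_\h-p)\to0$ in measure.
\end{proof}

Fix $R$ and $T$, and let $K$ be the support of $\chi$. For $x\in K$ put
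\[e_\h(x)=\int_{B_{2R}}\min\Big(1,\big|p(x)\cdot\nabla\psi_\h(x+\h X)-|p(x)|^2\big|\Big)\,dX.\]
For each $X$, we have $p(\cdot+\h X)\to p$ in measure. So Proposition \ref{P:micro}
gives $\ep_\h^2:=\int_Ke_\h\to0$. Call $x\in K$ \emph{good} if
\[k(x)R\ge R_0,\qquad|p(x)|\le T,\qquad\sup_{B_{2R}}|U_{\h,x}|\le T,\qquad e_\h(x)\le\ep_\h.\]
We claim that, for small $\h$, every good $x$ satisfies
\begin{equation}\label{E:good}
\HH^{d-1}(\{U_{\h,x}=0\}\cap B_R)\ge c_d\,k(x)|B_R|.
\end{equation}
If not, take a sequence of counterexamples $x_\h$. We may assume that
$p(x_\h)\to p_0$, $q(x_\h)\to q_0$ and $U_{\h,x_\h}\to U$ in $C^1_{loc}(B_{2R})$.
Then $U(0)=1$ and $\Delta U=q_0U$. Since $e_\h(x_\h)\to0$, we also have
$p_0\cdot\nabla U=|p_0|^2U$. So $W=e^{-p_0\cdot X}U$ satisfies
\[p_0\cdot\nabla W=0,\qquad\Delta W+k_0^2W=0,\qquad
k_0=(|p_0|^2-q_0)^{1/2}=\lim k(x_\h).\]
By \eqref{E:Log}, the regular part of $\{U=0\}\cap B_R$ has measure at least
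$2c_dk_0|B_R|$. By the implicit function theorem, the lower limit of the nodal
volumes of $U_{\h,x_\h}$ in $B_R$ is at least as large. This contradiction proves
\eqref{E:good}.

The upper bound shows that the measures $\h\,\HH^{d-1}|_{Z_\h}$ are locally bounded. Hence, by
Fubini's theorem and the continuity of $\chi$,
\[\h\int_{Z_\h}\chi\,d\HH^{d-1}+o(1)
=\int\chi(x)\frac{\HH^{d-1}(\{U_{\h,x}=0\}\cap B_R)}{|B_R|}\,dx
\ge c_d\int_{\text{good}}\chi k.\]
Let $\h\to0$, then $T\to\infty$, and then $R\to\infty$. By Proposition \ref{P:micro}
and the integrability of $\chi k$, we obtain the lower bound in \eqref{E:goal}. \qed

\section{Proof of Theorem \ref{T:half}}
We may take $B=B_1$ and $\fint_Bv^2=1$. By \S\ref{S:elliptic}, $v$ is holomorphic on
a complex neighborhood of $\overline{B_{0.9}}$ that depends only on $S$. It satisfies
\begin{equation}\label{E:v}
\h\Delta v=2\nabla S\cdot\nabla v+(\Delta S)v.
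\end{equation}

\begin{Lem}\label{L:gauss}
There are $c,C>0$ such that
$\int_{B_{0.7}}|v(x+iy)|^2dx\le Ce^{C|y|^2/\h}$ for $|y|\le c$.
\end{Lem}
\begin{proof}
Write $y=s_0\theta$ with $|\theta|=1$ and $s_0>0$. For $0\le s\le s_0$, put
$v_s(x)=v(x+is\theta)$ and
\[K=\frac1{10s_0},\qquad\Lambda=\frac{s_0}\h,\qquad
\chi=(0.9-Ks-|x|)_+,\qquad\mu=\frac{\chi^3}{K+\Lambda\chi}.\]
Multiply \eqref{E:v}, evaluated at $x+is\theta$, by $\mu\overline{v_s}$. Take real
parts and integrate by parts, both in the Laplacian and in the term
$\re\nabla S\cdot\nabla|v_s|^2$. Since $|\im\nabla S|\le Cs_0$ and
$|\nabla\mu|\le3\mu/\chi$, the Cauchy-Schwarz inequality gives
\[\int\mu|\nabla v_s|^2\le C\int\mu\Big(\frac1{\chi^2}+\frac1{\h\chi}+\frac{s_0^2}{\h^2}\Big)|v_s|^2
\le C\int\Big(\frac\chi K+\Lambda\chi^2\Big)|v_s|^2.\]
Let $F(s)=\int\chi^2|v_s|^2$. We have $|\partial_sv_s|\le|\nabla v_s|$ and
$2\chi^2|v_s||\nabla v_s|\le(K\chi+\Lambda\chi^2)|v_s|^2+\mu|\nabla v_s|^2$. Therefore
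\[F'\le(-K+C/K)\int\chi|v_s|^2+C\Lambda F\le C\Lambda F\]
if $s_0$ is small. Gronwall's inequality gives the claim.
\end{proof}

Cover $\frac12B$ by the closed cubes $Q$ of a grid of small side $r\le r_0$ that meet it. Let
$M_Q$ be the supremum of $|v|$ on the complex $2r$-neighborhood of $Q$. The mean
value inequality and Lemma \ref{L:gauss} give $\sum_Qr^dM_Q^2\le Ce^{Cr^2/\h}$. By
concavity of the logarithm, $\sum_Qr^d\log M_Q\le C(1+r^2/\h)$.

By Jensen's formula, the number of zeros of $v$ on a coordinate segment in $Q$
is at most $\log_2(M_Q/|v(x)|)$, for any $x$ on the segment. Average over $x$,
integrate over the segments, and sum over the $d$ directions and over $Q$. This gives
\[\HH^{d-1}(\{u=0\}\cap\tfrac12B)\le\frac Cr\sum_Q\int_Q\log\frac{M_Q}{|v|}
\le\frac Cr\Big(1+\frac{r^2}\h+\int_B\log_+\frac1{|v|}\Big).\]
Since $\log_+|v|\le v^2$, the last integral is at most $|B|L$. Also $L\ge1$. Taking
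$r=\min(r_0,\sqrt{\h L})$ completes the proof. \qed

\end{document}
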